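# The horofunction boundary of the Teichmüller metric: classification, homotopy type and dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all horofunctions of the Teichmüller metric, that is, all points of the Gardiner–Masur boundary. We deduce that limits of Dehn multitwist orbits are dense in this boundary, and that the boundary deformation retracts onto Thurston's sphere. If Teichmüller space has complex dimension $\xi\ge2$, the topological dimension of the boundary lies between $\xi^2+\xi-1$ and $\xi^2+4\xi-1$. The boundary thus has larger dimension than Teichmüller space itself, and the compactification is not a ball.

## 1. Introduction

Let $S$ be an oriented surface of finite type and genus $g$, with
$$\xi=3g-3+\#\{\text{punctures}\}\ge2 .$$
Write $\mathcal T\cong\mathbb R^{2\xi}$ for its Teichmüller space, $\mathcal S$ for the set of essential simple closed curves, and $\mathcal{ML}$ for the space of measured laminations, identified with measured foliations. Put $\|F\|_X=\operatorname{Ext}_X(F)^{1/2}$.

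The Gardiner–Masur compactification $\overline{\mathcal T}=\mathcal T\cup\partial\mathcal T$ is the closure of the image of the embedding $X\mapsto[\|\cdot\|_X]\in P(\mathbb R_{\ge0}^{\mathcal S})$ [GM]. Liu and Su [LS] proved that it is the horofunction compactification of the Teichmüller metric. A point $[E]\in\partial\mathcal T$ corresponds to the horofunction
$$X\mapsto\log\sup_{\gamma\in\mathcal S}\frac{E(\gamma)}{\|\gamma\|_X}+\text{const}.$$
They asked which boundary points are Busemann points, whether these are dense, and what the structure of $\partial\mathcal T$ is.

### Previous results

The boundary properly contains Thurston's sphere $\mathcal{PML}\cong S^{2\xi-1}$ [GM]. Walsh [W2] computed all Busemann points, and Miyachi [Miy] found non-Busemann points. Fortier Bourque [FB] computed the limits of multitwist orbits.

Azemar [Az] showed that Busemann points are not dense, that $\partial\mathcal T$ is path connected, and that it retracts onto $\mathcal{PML}$. Azemar and Fortier Bourque [AFB] showed that Busemann points are nowhere dense.

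Liu and Shi [LSh] showed that projective limits of diverging mapping classes have the form $\sum_j i(\cdot,E_j)F_j$, with the $E_j$ pairwise disjoint and the $F_j$ pairwise disjoint. They used such limits to describe the closures of mapping class group orbits in $\overline{\mathcal T}$.

No formula was known for a general boundary point (see [LST]). It was also open whether $\overline{\mathcal T}$ is homeomorphic to a closed ball [AFB, §1].

### New results

Call $F,G\in\mathcal{ML}$ *disjoint* if $i(F,G)=0$. Disjoint laminations can be added. A nonzero lamination is *indecomposable* if it is a weighted curve or an ergodic measure on a minimal lamination. We need three definitions.

* An *ergodic system* is a tuple $\mu=(\mu_1,\dots,\mu_\xi)$ of pairwise disjoint laminations whose nonzero entries are indecomposable and pairwise non-proportional.
* The set $\mathcal P$ of *pants matrices* is the closure of the set of $\xi\times\xi$ matrices $\big(a_jb_k\,i(\alpha_j,\beta_k)\big)$, where $\alpha,\beta$ are ordered pants decompositions and $a_j,b_k>0$.
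* A *noded surface* $Y$ consists of a possibly empty multicurve $\sigma$, the *nodes*, and a marked punctured Riemann surface structure $Y_W$ on each component $W$ of $S\setminus\sigma$. A lamination disjoint from $\sigma$ has the form $F=\sum_WF_W+\sum_{s\in\sigma}w_ss$, and we set
$$\operatorname{Ext}_Y(F)=\sum_W\operatorname{Ext}_{Y_W}(F_W)+\sum_{s\in\sigma}w_s^2 .$$

**Theorem A (classification).** *The points of $\partial\mathcal T$ are exactly the projective classes of the nonzero functions*
$$E(\gamma)=\operatorname{Ext}_Y\Big(\sum_{j,k}c_{jk}\,i(\gamma,\mu_j)\,\nu_k\Big)^{1/2},\tag{1}$$
*where $Y$ is a noded surface, $c\in\mathcal P$, and $\mu,\nu$ are ergodic systems with every $\nu_k$ disjoint from the nodes.*

Walsh's Busemann points are the case $c=I$ with all $\nu_k$ nodes.

**Theorem B (density).** *The points $\lim_n\tau^nX$, where $X\in\mathcal T$ and $\tau$ is a positive Dehn multitwist about a pants decomposition, are dense in $\partial\mathcal T$.*

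**Theorem C (homotopy type).** *$\partial\mathcal T$ strongly deformation retracts onto $\mathcal{PML}$. In particular it is homotopy equivalent to $S^{2\xi-1}$.*

**Theorem D (dimension).** *The covering dimension of the boundary satisfies*
$$\xi^2+\xi-1\le\dim\partial\mathcal T\le\xi^2+4\xi-1 .$$
*For closed surfaces it is therefore asymptotic to $9g^2$.*

**Corollary E.** *$\overline{\mathcal T}$ is not a manifold, with or without boundary, so it is not a ball. The boundary $\partial\mathcal T$ is not a closed manifold, so it is not a sphere of any dimension.*

*Proof.* By Theorem D, $d=\dim\partial\mathcal T>2\xi$. The space $\overline{\mathcal T}$ is connected and has an open subset homeomorphic to $\mathbb R^{2\xi}$, which gives the first claim. A closed $d$-manifold has nonzero mod 2 homology in degree $d$, so the second claim follows from Theorem C. ∎

We show that $\mathcal P$ is a semigroup with nonempty interior, and that it consists of all nonnegative matrices when $\xi=2$. We do not give a finite description of $\mathcal P$ for $\xi\ge3$, and we do not determine the linear term of the dimension. The data in (1) are not unique.

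The proof of Theorem A has three steps. Section 3 makes Minsky's estimate for extremal length [Min] asymptotically exact. Section 4 uses this to find disjoint curves dual to the ergodic components of a lamination. Section 5 uses those curves to determine exactly which maps are limits of mapping classes.

## 2. Background

We use the following known facts.

**(B1) Laminations** [FLP, PH]. The map $F\mapsto i(F,\cdot)$ is a closed embedding $\mathcal{ML}\to\mathbb R^{\mathcal S}$, and weighted curves are dense. We fix a finite filling set $\Gamma_0\subset\mathcal S$ such that $\mathcal{ML}\to\mathbb R^{\Gamma_0}$ is already an embedding. Each lamination is uniquely a sum of at most $\xi$ non-proportional indecomposables. Hence any set of pairwise disjoint laminations lies in the cone spanned by one ergodic system.

**(B2) Extremal length** [HM, K, GM]. We have $\|F\|_X\le e^{d_{\mathcal T}(X,X')}\|F\|_{X'}$. Each $F$ is the vertical foliation of a unique quadratic differential on $X$, whose area is $\|F\|_X^2$. Let $F^\perp$ be its horizontal foliation. The map $F\mapsto F^\perp$ is continuous, homogeneous and norm-preserving. If $F\ne0$, no nonzero lamination is disjoint from both $F$ and $F^\perp$. Finally,
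$$i(F,G)\le\|F\|_X\|G\|_X,$$
and for $F\neq0$ equality holds exactly when $G$ is a multiple of $F^\perp$. In particular $\|F\|_X=\max_{\|G\|_X\le1}i(F,G)$.

**(B3) Dehn–Thurston coordinates** [PH]. A pants decomposition $P$ gives a homogeneous homeomorphism $\mathcal{ML}\to(\mathbb R^2/\pm1)^P$ with coordinates $z_s=\pm(m_s,t_s)$. Here $m_s(F)=i(F,s)$. If $m_s(F)=0$, then $|t_s(F)|$ is the weight of $s$ in $F$. The Dehn twist $\tau_s$ acts by $t_s\mapsto t_s+m_s$ and fixes the other coordinates.

**(B4) Two results of Walsh.** Let $G_1,\dots,G_r$ be pairwise disjoint, non-proportional indecomposables, and put $x(F)=(i(F,G_j))_j\in\mathbb R^r$.

* Each standard basis vector $e_j$ lies in the closure of $x(\mathbb R_{>0}\mathcal S)$ ([W1, §6]; see also [LSh, §2.1]).
* Let $X_t$ be a Teichmüller ray with vertical foliation proportional to $\sum G_j$. After rescaling each $G_j$, the quantity $e^{-t}\|F\|_{X_t}$ converges to the Euclidean norm $|x(F)|$ for every $F$ [W2, Theorem 1]. It is non-increasing in $t$ by (B2).

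Let $\mathcal C\subset\mathbb R^{\mathcal S}$ be the set of pointwise limits of functions $\varepsilon_n\|\cdot\|_{X_n}$, where $X_n\in\mathcal T$ and $\varepsilon_n\to0^+$. A diagonal argument shows that $\mathcal C$ is a closed cone. Since $\sum_{\gamma\in\Gamma_0}\|\gamma\|_X$ is a proper function on $\mathcal T$, we have
$$\partial\mathcal T=(\mathcal C\setminus\{0\})/\mathbb R_{>0}.$$

## 3. Extremal length near a noded surface

Fix a multicurve $\sigma$ and Dehn–Thurston coordinates for a pants decomposition $P\supset\sigma$. Let $F^\flat$ be obtained from $F$ by setting $t_s=0$ for $s\in\sigma$. Write $u\wedge v$ for the determinant of two plane vectors. The following estimate is of a familiar type; compare [Min, LuS].

**Lemma 3.1.** *For $F,G\in\mathcal{ML}$,*
$$i(F,G)=i(F^\flat,G^\flat)+\sum_{s\in\sigma}|z_s(F)\wedge z_s(G)|+O\Big(\sum_{s\in\sigma}m_s(F)m_s(G)\Big),$$
*with a constant independent of $F$ and $G$. In particular, taking $\sigma=\{s\}$,*
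$$|z_s(F)\wedge z_s(G)|\le i(F,G)+C\,m_s(F)m_s(G).\tag{2}$$

*Proof.* By homogeneity and continuity we may assume that $F$ and $G$ are integral multicurves in Dehn–Thurston standard position. Cut $S$ into annuli around the curves of $\sigma$ and complementary subsurfaces $W$. Give each $W$ a hyperbolic metric with geodesic boundary.

In each $W$, straighten closed curves to geodesics and arcs to orthogeodesics. Push coincident ones, from $F$ or $G$, slightly apart. Then straighten the strands in the annuli.

Each endpoint slides a bounded distance along $\partial W$. Indeed, a lifted arc begins with one of finitely many types of standard arcs in a pair of pants. This initial arc reaches a lift of a curve of $P$, and the lifted arc either ends there or crosses and never returns. The foot of the orthogeodesic therefore lies in the projection of that lift to the initial boundary line.

Thus, if $m_s(F)>0$, each strand of $F$ winds $t_s(F)/m_s(F)+O(1)$ times around the annulus of $s$. The number of crossings of our representatives is therefore
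$$n_0+\sum_s|z_s(F)\wedge z_s(G)|+O\Big(\sum_sm_s(F)m_s(G)\Big),$$
where $n_0$ counts the crossings outside the annuli. This also holds when some $m_s$ vanishes. The number $n_0$ is the same for the pair $(F^\flat,G^\flat)$. It remains to show that the number of crossings exceeds $i(F,G)$ by at most $2\sum_sm_s(F)m_s(G)$.

The universal cover of $S$ is a tree of strips and lifted subsurfaces. Two lifted curves cross at most once in each of these regions. If they cross in a lifted subsurface, they do not leave it through a common boundary line, since distinct perpendiculars to a line are disjoint. In that case they cross only once. Lifts that cross exactly once are linked at infinity, so their crossing is counted by $i(F,G)$.

Every remaining crossing lies in a strip, and on one side of the strip the two lifts leave the adjacent lifted subsurface through the same boundary line. Fix a strand of $F$, a strand of $G$ and a side of the annulus. At most one crossing of these strands has this property, because distinct translates along the strip leave through distinct boundary lines. This gives the required bound. ∎

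Let $Y$ be a noded surface with nodes $\sigma$. Its *pieces* are its components and its nodes. Put
$$\widehat{\mathcal{ML}}=\prod_W\mathcal{ML}(W)\times\prod_{s\in\sigma}(\mathbb R^2/\pm1).$$
We treat each node as a square torus: $i(u,v)=|u\wedge v|$, the norm is Euclidean, and $\perp$ is rotation by a right angle. On the product, define $i$ and $\|\cdot\|^2$ by summing over the pieces, and define $\perp$ piece by piece. By Cauchy–Schwarz, the inequality in (B2) and its equality case hold in $\widehat{\mathcal{ML}}$.

Choose disjoint coordinate discs $|z|\le1$ and $|z'|\le1$ at the two punctures of each node. For $M=(M_s)_{s\in\sigma}$, let $Y[M]\in\mathcal T$ be the surface plumbed by $zz'=e^{-2\pi M_s}$. The two discs are thus replaced by a flat cylinder $[0,M_s]\times\mathbb R/\mathbb Z$. We mark these surfaces consistently by stretching the cylinders.

Let $F^\circ\in\prod_W\mathcal{ML}(W)$ be obtained from $F$ by setting $z_s=0$ for $s\in\sigma$. By (B3),
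$$\Theta_M(F)=\Big(F^\circ,\ \big(M_s^{1/2}m_s(F),\,M_s^{-1/2}t_s(F)\big)_{s\in\sigma}\Big)$$
defines a homogeneous homeomorphism $\mathcal{ML}\to\widehat{\mathcal{ML}}$.

**Proposition 3.2.** *Suppose that $M^n_s\to\infty$ for all $s\in\sigma$, that $\Theta_{M^n}F_n\to\hat F$, and that $\Theta_{M^n}G_n\to\hat G$. Then*
$$i(F_n,G_n)\to i(\hat F,\hat G),\qquad\|F_n\|_{Y[M^n]}\to\|\hat F\|.$$
*Consequently $\|F\|_{Y[M^n]}/\|\Theta_{M^n}F\|\to1$ uniformly in $F\ne0$.*

*Proof.* We have $m_s(F_n)\to0$, so $F_n^\flat\to\sum_W\hat F_W$, and likewise for $G_n$. The map $\Theta_M$ preserves determinants. The first limit now follows from Lemma 3.1.

We next prove that $\liminf\|F_n\|_{Y[M^n]}\ge\|\hat F\|$. We may assume these norms are bounded. Let $q_n$ be the differential of $F_n$ and let $\operatorname{Area}_n$ be its area measure. The $q_n$-length of a curve is at least its intersection number with $F_n$. The $q_n$ are holomorphic with bounded area, so they are uniformly bounded on compact subsets of each $Y_W$.

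In each component $W$ other than a pair of pants, choose a relatively compact annulus $A_W\subset Y_W$ with essential core $\delta_W$. The length–area inequality gives
$$\operatorname{Area}_n(A_W)\ge\operatorname{mod}(A_W)\,i(F_n,\delta_W)^2\longrightarrow\operatorname{mod}(A_W)\,i(\hat F_W,\delta_W)^2 .$$
By (B2), suitable choices make the limit arbitrarily close to $\|\hat F_W\|^2$.

Now fix $R$ so large that the cylinders $C_s=[R,M_s^n-R]\times\mathbb R/\mathbb Z$ miss these annuli. Fix a node $s$ and $\kappa\in\mathbb R$, and write $M=M_s^n$ and $k=\lfloor\kappa M\rfloor$. Take a curve $\delta$ that misses the other nodes and has $d=i(\delta,s)>0$.

The curve $\tau_s^k\delta$ is represented by arcs of bounded length in a fixed compact part of $Y$, together with $d$ copies of a straight segment across $C_s$. This segment has Euclidean length $((M-2R)^2+k^2)^{1/2}$ and may be rotated freely around the cylinder. Averaging over rotations and applying Cauchy–Schwarz gives
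$$i(F_n,\tau_s^k\delta)\le d\,\big((1+\kappa^2+o(1))\,M\operatorname{Area}_n(C_s)\big)^{1/2}+O(1).$$
By (2), the left side is at least $dM^{1/2}\big(|\hat F_s\wedge(1,\kappa)|-o(1)\big)$. Hence
$$\liminf\operatorname{Area}_n(C_s)\ge\sup_\kappa\frac{|\hat F_s\wedge(1,\kappa)|^2}{1+\kappa^2}=\|\hat F_s\|^2 .$$
Summing over the disjoint regions $A_W$ and $C_s$ proves the lower bound.

For the upper bound, assume $F_n\neq0$ and let $H_n$ be the multiple of $F_n^\perp$ with $\|\Theta_{M^n}H_n\|=1$. Any subsequence has a further subsequence along which $\Theta_{M^n}H_n\to\hat H$. Along it, the two statements already proved give
$$\limsup\|F_n\|_{Y[M^n]}=\limsup\frac{i(F_n,H_n)}{\|H_n\|_{Y[M^n]}}\le i(\hat F,\hat H)\le\|\hat F\|.$$
The last assertion follows from homogeneity and compactness of the unit sphere. ∎

**Models of sequences.** Let $X_n$ be any sequence in $\mathcal T$. After passing to a subsequence, there are a noded surface $Y$, mapping classes $\varphi_n$ and moduli $M^n_s\to\infty$ with
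$$d_{\mathcal T}(\varphi_nX_n,Y[M^n])\to0 .$$
To see this, take a limit $Y$ in the Deligne–Mumford compactification and use plumbing coordinates near it (see [HK]). They present $X_n$ as a plumbing of a $(1+o(1))$-quasiconformal deformation of $Y$ supported away from the nodes. The arguments of the plumbing parameters are removed by shearing the long cylinders, with dilatation $1+o(1)$.

We call this a *model* of the sequence and put $\Theta_n=\Theta_{M^n}\circ\varphi_n$. By (B2), Proposition 3.2 holds for $X_n$ and $\Theta_n$. In particular, if $\|F_n\|_{X_n}$ is bounded, then $\Theta_nF_n$ has a convergent subsequence.

**Lemma 3.3 (common twisting).** *Let $s\in P$. Let $(F_n^a)_n$ be a family of sequences, indexed by $a$, with $i(F_n^a,s)\to0$ for each $a$. Assume one of the following.*

1. *$F_n^a=\varepsilon_n\varphi_na$ for $a\in\mathcal S$, where $\varepsilon_n\to0$ and the $\varphi_n$ are mapping classes.*
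2. *For each $n$, the $F_n^a$ are pairwise disjoint and at least one of them crosses $s$.*

*Then there are real numbers $N_n$, independent of $a$, with $t_s(F_n^a)=N_nm_s(F_n^a)+o(1)$ for each $a$. Consequently:*

* *if $F_n^a\to F^a$, the weight of $s$ in $F^a$ is $\lim|N_n|\,i(F_n^a,s)$;*
* *if $s\in\sigma$, $M_s^n\to\infty$ and $\Theta_{M^n}F_n^a\to\hat F^a$, then $\|\hat F^a_s\|=\lim r_n\,i(F_n^a,s)$, where $r_n=(M_s^n+N_n^2/M_s^n)^{1/2}$.*

*Proof.* In case 1, choose $a_n\in\Gamma_0$ with $m_s(\varphi_na_n)\ge1$, and let $N_n$ be the ratio $t_s/m_s$ for $\varphi_na_n$. By (2),
$$|t_s(F_n^a)-N_nm_s(F_n^a)|\le\varepsilon_n\,i(a,a_n)+Cm_s(F_n^a)\to0 .$$
In case 2, let $N_n$ be the ratio $t_s/m_s$ for a member that crosses $s$. Then (2) bounds the same difference by $Cm_s(F_n^a)$. The consequences follow from (B3) and the definition of $\Theta_M$. ∎

## 4. Curves dual to ergodic components

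For a minimal lamination, part (a) below is a theorem of Lenzhen and Masur [LM, Theorem C]. The idea that ergodic components separate into different pieces of a limit surface appears there and in [McM]. We need all three parts together.

**Proposition 4.1.** *Let $G_1,\dots,G_r$ be pairwise disjoint, non-proportional indecomposables. There are multicurves $(\beta_1^n,\dots,\beta_r^n)$ with the following properties.*

*(a) $[\beta_j^n]\to[G_j]$ in $\mathcal{PML}$.*

*(b) If $G_j$ is a weighted curve, then $\beta_j^n$ is that curve. Otherwise there are $b_j^n>0$ with $b_j^n\,i(\beta_j^n,G_k)\to\delta_{jk}$ for all $k$.*

*Moreover:*

*(c) The vectors $x(F)=(i(F,G_j))_j$, for $F\in\mathcal{ML}$, are dense in $\mathbb R_{\ge0}^r$.*

*Proof.* Rescale the $G_j$ as in (B4), and let $X_n$ be the point of the ray at time $n$. For $y\in\mathbb R^r_{\ge0}$ put $G_y=\sum y_jG_j$. For every $F$,
$$i(F,G_y)\le|x(F)|\,|y|\le e^{-n}\|F\|_{X_n}|y| .$$
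Hence $\|e^nG_y\|_{X_n}\le|y|$.

Take a model of $(X_n)$. After passing to a subsequence,
$$\Theta_n(e^{-n}\gamma)\to\hat\gamma\quad(\gamma\in\mathcal S),\qquad\Theta_n(e^nG_j)\to\hat G_j .$$
By Proposition 3.2, the $\hat G_j$ are pairwise disjoint, $\|\hat\gamma\|=|x(\gamma)|$, and $i(\hat\gamma,\hat G_j)=x_j(\gamma)$.

Put $\hat G_y=\sum y_j\hat G_j$. For every $\hat H\in\widehat{\mathcal{ML}}$,
$$i(\hat G_y,\hat H)=\lim i(e^nG_y,\Theta_n^{-1}\hat H)\le|y|\,\|\hat H\|,$$
so $\|\hat G_y\|\le|y|$. Taking $y=x(\gamma)$ gives
$$|y|^2=i(\hat\gamma,\hat G_y)\le\|\hat\gamma\|\,\|\hat G_y\|\le|y|^2 .$$
The equality case of (B2) now yields
$$\hat\gamma=(\hat G_{x(\gamma)})^\perp.\tag{3}$$

Thus $i(\hat G_y^\perp,\hat G_k)=y_k$ for $y\in x(\mathbb R_{>0}\mathcal S)$. By (B4) and continuity this also holds for $y=e_j$, so
$$i(\hat G_j^\perp,\hat G_k)=\delta_{jk}.$$
In particular $\hat G_j\ne0$. For $k\ne j$, the element $\hat G_k$ is disjoint from both $\hat G_j$ and $\hat G_j^\perp$. It therefore vanishes on every piece where $\hat G_j$ does not. So the $\hat G_j$ live on pairwise disjoint sets of pieces.

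It follows that $i(\hat G_y^\perp,\hat G_k)=y_k$ for all $y\ge0$. The laminations $F_n=e^n\Theta_n^{-1}(\hat G_y^\perp)$ then satisfy $x(F_n)\to y$, which proves (c).

For each $j$, choose a piece on which $\hat G_j\ne0$. On that piece, (3) reads $\hat\gamma=i(\gamma,G_j)\,\hat G_j^\perp$.

Suppose first that the piece is a component $W$. Choose a curve $\beta_j\subset W$ that crosses both $\hat G_j$ and $\hat G_j^\perp$, and put $\beta_j^n=\varphi_n^{-1}\beta_j$. By Proposition 3.2,
$$e^{-n}i(\gamma,\beta_j^n)\to i(\gamma,G_j)\,i(\hat G_j^\perp,\beta_j),\qquad e^n\,i(G_k,\beta_j^n)\to\delta_{jk}\,i(\hat G_j,\beta_j).$$
These give (a) and the limit in (b).

Suppose instead that the piece is a node $s$, and put $\beta_j^n=\varphi_n^{-1}s$. Case 1 of Lemma 3.3 gives
$$r_ne^{-n}i(\gamma,\beta_j^n)\to i(\gamma,G_j)\,\|(\hat G_j)_s\|,$$
which proves (a). If $G_j$ is not a weighted curve, it crosses $\beta_j^n$ for large $n$, since otherwise $z_s(\varphi_nG_j)=0$. Case 2 of Lemma 3.3 then gives numbers $r'_n$ with
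$$r_n'e^n\,i(G_k,\beta_j^n)\to\delta_{jk}\|(\hat G_j)_s\| .$$

The curves $\beta_j^n$ come from distinct pieces, so they form a multicurve. Finally, suppose $G_k$ is a weighted curve. Then $\|G_k\|_{X_n}\to0$, while $\|\beta_j^n\|_{X_n}$ is bounded. By (B2) and the integrality of intersection numbers of curves, $i(G_k,\beta_j^n)=0$ for all $j$ and all large $n$. We may therefore replace $\beta_k^n$ by the support of $G_k$. The curves remain distinct by (a). ∎

## 5. Limits of mapping classes

A *frame* is a limit in $\mathcal{ML}^\xi$ of weighted ordered pants decompositions $a\alpha=(a_1\alpha_1,\dots,a_\xi\alpha_\xi)$ with $a_j>0$. The entries of a frame are pairwise disjoint. Permuting the entries, or multiplying them by nonnegative numbers, gives another frame. By Proposition 4.1(a), every ergodic system is a frame.

For frames $\mu,\nu$, define $A_{\mu,\nu}:\mathcal S\to\mathcal{ML}$ by
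$$A_{\mu,\nu}(\gamma)=\sum_ji(\gamma,\mu_j)\,\nu_j .$$
This depends continuously on $(\mu,\nu)$ in the topology of pointwise convergence.

Let $\mathcal B$ be the closed cone of pointwise limits of maps $\varepsilon_n\varphi_n:\mathcal S\to\mathcal{ML}$, where the $\varphi_n$ are mapping classes and $\varepsilon_n\to0^+$. Its projectivization is the boundary of the mapping class group studied in [LSh].

Let $\mathcal B_0$ be the closure of the set of maps $\psi\circ A_{\alpha,p\alpha}$, where $\psi$ is a mapping class, $\alpha$ is a pants decomposition and $p\in\mathbb R^\xi_{>0}$. By (B3),
$$\frac1n\prod_k\tau_{\alpha_k}^{\pm\lfloor np_k\rfloor}\longrightarrow A_{\alpha,p\alpha}.\tag{4}$$
Hence $\mathcal B_0\subset\mathcal B$.

We use one fact about the surfaces of complexity two. Every pants decomposition $(a_1,a_2)$ of such a surface extends to a *pentagon* $a_1,\dots,a_5$, in which cyclically consecutive curves are disjoint and all other pairs cross. This is standard for the five-holed sphere, and the two-holed torus has an isomorphic curve complex [Luo].

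**Lemma 5.1.** *$A_{\mu,\nu}\in\mathcal B_0$ for all frames $\mu,\nu$.*

*Proof.* Fix an ordered pants decomposition $\alpha$. Call an ordered pants decomposition $\beta$ *good* if $A_{\alpha,b\beta}\in\mathcal B_0$ for all positive weights $b$. Then $\alpha$ is good.

Suppose $\beta$ is good and $\beta'$ differs from it only in the $k$-th curve. The twist about $\beta'_k$ fixes the other curves, and
$$n^{-1}\tau_{\beta_k'}^n\beta_k\to i(\beta_k,\beta_k')\,\beta_k' .$$
Since $\mathcal B_0$ is closed and invariant under postcomposition with mapping classes, $\beta'$ is good.

Such moves connect all unordered pants decompositions [HT]. They also transpose any two curves that bound a common pair of pants, by means of a pentagon:
$$(a_1,a_2),\ (a_3,a_2),\ (a_3,a_4),\ (a_5,a_4),\ (a_5,a_1),\ (a_2,a_1).$$
These transpositions generate the symmetric group because $S$ is connected. So every $\beta$ is good, for every $\alpha$. Taking limits proves the lemma. ∎

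For a nonnegative matrix $c$ and a frame $\nu$, write $c\nu=(\sum_kc_{jk}\nu_k)_j$.

**Lemma 5.2.**

1. *If $c\in\mathcal P$ and $\nu$ is a frame, then $c\nu$ is a frame.*
2. *Let $\nu$ be an ergodic system, and let $c$ be a nonnegative matrix whose $k$-th column vanishes whenever $\nu_k=0$. If $c\nu$ is a frame, then $c\in\mathcal P$.*

*Proof.* For part 1, it suffices to treat $c_{jk}=a_jb_k\,i(\alpha_j,\beta_k)$. By Lemma 5.1 we can write $A_{\beta,b\nu}=\lim\varepsilon_n\varphi_n$. Then $c\nu=\lim_n(\varepsilon_na_j\varphi_n\alpha_j)_j$ is a frame.

For part 2, choose weighted pants decompositions $\lambda^n\to c\nu$. We may assume that they contain none of the closed curves among the $\nu_k$. Indeed, a pants curve $s$ can be replaced by a suitably weighted $\tau_s^N\delta$, where $N$ is large and $\delta$ crosses $s$ and misses the other pants curves.

If $\nu_k$ is a weighted curve $s$, case 2 of Lemma 3.3 gives numbers $b_k^n\ge0$ with
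$$c_{jk}=\lim_nb_k^n\,i(\lambda_j^n,s)\quad\text{for all }j.$$
For the other nonzero $\nu_k$, take the multicurves $\beta^l$ that Proposition 4.1 associates with $\nu$. Then
$$c_{jk}=\lim_l\lim_nb_k^l\,i(\lambda_j^n,\beta_k^l).$$
Each $\beta^l$ contains the closed curves $s$ above. Complete it to a pants decomposition, giving the new curves weight zero. The two formulas exhibit $c$ as an iterated limit of elements of $\mathcal P$. ∎

**Theorem 5.3.** *$\mathcal B=\mathcal B_0=\{A_{\mu,c\nu}:\ \mu,\nu\text{ ergodic systems},\ c\in\mathcal P\}$.*

*Proof.* By Lemmas 5.1 and 5.2, the third set lies in $\mathcal B_0\subset\mathcal B$.

Conversely, let $A=\lim\varepsilon_n\varphi_n\in\mathcal B$. For curves $\gamma,\delta$ we have $i(\gamma,\varepsilon_n\varphi_n^{-1}\delta)\to i(A\gamma,\delta)$. So $\varepsilon_n\varphi_n^{-1}\delta$ converges to a lamination $A^*\delta$ with $i(\gamma,A^*\delta)=i(A\gamma,\delta)$. These laminations are pairwise disjoint, because
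$$i(A^*\delta,A^*\delta')=\lim\varepsilon_n^2\,i(\delta,\delta')=0 .$$
Hence there is one ergodic system $\mu$ with $A^*\delta=\sum_jw_j(\delta)\mu_j$ for all $\delta$. Give its closed curves weight one, and put $w_j=0$ when $\mu_j=0$.

Let $\beta^l$ be the multicurves that Proposition 4.1 associates with $\mu$. We construct laminations $\lambda_j$ with $i(\lambda_j,\cdot)=w_j$.

* If $\mu_j=0$, put $\lambda_j=0$.
* If $\mu_j$ is a curve, case 1 of Lemma 3.3, applied to $\varepsilon_n\varphi_n^{-1}$, gives numbers $a_j^n\ge0$ with $w_j(\delta)=\lim_na_j^n\,i(\varphi_n\mu_j,\delta)$. Put $\lambda_j=\lim_na_j^n\varphi_n\mu_j$.
* Otherwise, $i(b_j^lA\beta_j^l,\delta)=b_j^l\,i(\beta_j^l,A^*\delta)\to w_j(\delta)$. Put $\lambda_j=\lim_l\lim_nb_j^l\varepsilon_n\varphi_n\beta_j^l$.

These limits exist by (B1). The tuple $\lambda$ is an iterated limit of weightings of the multicurves $\varphi_n\beta^l$, so it is a frame. Moreover,
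$$i(A\gamma,\delta)=\sum_ji(\gamma,\mu_j)\,i(\lambda_j,\delta),$$
so $A=A_{\mu,\lambda}$. By (B1) and Lemma 5.2, $\lambda=c\nu$ for an ergodic system $\nu$ and some $c\in\mathcal P$. ∎

Let $e_{jk}$ denote the matrix units.

**Proposition 5.4.** *The set $\mathcal P$ is closed under products and transposition. It contains the permutation matrices, the nonnegative diagonal matrices, and $I+te_{jk}$ for all $t\ge0$. Consequently:*

* *$\exp J\in\mathcal P$ for every nonnegative matrix $J$;*
* *$I$ lies in the closure of the interior of $\mathcal P$;*
* *if $\xi=2$, every nonnegative matrix lies in $\mathcal P$.*

*Proof.* Invariance under transposition is clear from the definition. For a pants decomposition $\alpha$, Lemma 5.2 gives
$$\mathcal P=\{c\ge0:c\alpha\text{ is a frame}\}.$$
Together with part 1 of that lemma, this proves the claims about products, permutations and diagonal matrices.

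Order $\alpha$ so that $(\alpha_1,\alpha_2)=(a_1,a_2)$ belongs to a pentagon in the complement of the other curves. Apply $\tau_{a_1}^{\lfloor un\rfloor}\tau_{a_2}^n$ to $(a_3,a_4,\alpha_3,\dots,\alpha_\xi)$, rescale the first two entries, and let $n\to\infty$. We obtain the frame $(a_1,ta_1+a_2,\alpha_3,\dots,\alpha_\xi)$, where $t=u\,i(a_4,a_1)/i(a_4,a_2)$ is an arbitrary positive number. Conjugating by permutations gives all $I+te_{jk}$ with $j\neq k$.

The map $J\mapsto\Pi(J)=\prod_{j,k}(I+J_{jk}e_{jk})$, with the factors in any fixed order, sends nonnegative matrices into $\mathcal P$. Its derivative at $0$ is the identity. This gives the second consequence, and the first follows from $\exp J=\lim\Pi(J/n)^n$.

Finally, a positive $2\times2$ matrix with positive determinant has an LDU factorization with nonnegative factors. Permutations and limits give all other nonnegative $2\times2$ matrices. ∎

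## 6. Proofs of Theorems A and B

**Every element of $\mathcal C$ has the form (1).** Let $E=\lim\varepsilon_n\|\cdot\|_{X_n}$ with $\varepsilon_n\to0$. Take a model of $(X_n)$ such that $\Theta_n(\varepsilon_n\gamma)\to\hat\gamma$ for every $\gamma\in\mathcal S$. Then $E(\gamma)=\|\hat\gamma\|$.

For each node $s$, case 1 of Lemma 3.3 gives numbers $N_{s,n}$ and $r_{s,n}$, independent of $\gamma$. The coordinates of $\varepsilon_n\varphi_n\gamma$ satisfy
$$m_s\to0,\qquad t_s=N_{s,n}m_s+o(1),\qquad r_{s,n}m_s\to\|\hat\gamma_s\| .$$
Put $\psi_n=\prod_{s\in\sigma}\tau_s^{\lfloor r_{s,n}-N_{s,n}\rfloor}$. The $s$-coordinate of $\varepsilon_n\psi_n\varphi_n\gamma$ is $(m_s,r_{s,n}m_s+o(1))$, which tends to $(0,\|\hat\gamma_s\|)$. The coordinates outside $\sigma$ are unchanged by $\psi_n$. Therefore
$$\varepsilon_n\psi_n\varphi_n\gamma\longrightarrow A\gamma:=\sum_W\hat\gamma_W+\sum_{s\in\sigma}\|\hat\gamma_s\|\,s .$$

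So $A\in\mathcal B$ and $E(\gamma)=\operatorname{Ext}_Y(A\gamma)^{1/2}$. By Theorem 5.3, $A=A_{\mu,c\nu}$. Replace by zero each $\nu_k$ that occurs in no $A\gamma$. The remaining $\nu_k$ are disjoint from $\sigma$, and $E$ has the form (1).

**Every function (1) lies in $\mathcal C$.** Let $\mathcal D$ be the closure of the set of functions $\gamma\mapsto\|A_{\alpha,p\alpha}\gamma\|_X$, where $X\in\mathcal T$, $\alpha$ is a pants decomposition and $p\in\mathbb Q_{>0}^\xi$. By (4), these functions lie in $\mathcal C$ and represent the multitwist limits of Theorem B, as in [FB]. Thus $\mathcal D\subset\mathcal C$. Since $\|\psi F\|_X=\|F\|_{\psi^{-1}X}$, we also have $\|A(\cdot)\|_X\in\mathcal D$ for all $A\in\mathcal B_0$ and $X\in\mathcal T$.

Let $E$ be given by (1). Each nonzero $\nu_k$ is a weighted node or lies in a component of $Y$. Let $\nu^n$ be obtained from $\nu$ by multiplying the weighted nodes by $\sqrt n$. Put $A_n=A_{\mu,c\nu^n}\in\mathcal B_0$ and $M^n=(n,\dots,n)$.

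Then $\Theta_{M^n}(A_n\gamma)$ is independent of $n$ and has norm $E(\gamma)$. By Proposition 3.2, $\|A_n\gamma\|_{Y[M^n]}\to E(\gamma)$. Hence $E\in\mathcal D$.

It follows that $\mathcal C=\mathcal D$ is exactly the set of functions (1). This proves Theorems A and B. ∎

By (1), no nonzero $E\in\mathcal C$ vanishes on all of $\Gamma_0$. Hence
$$\partial\mathcal T\cong\mathcal C_1:=\Big\{E\in\mathcal C:\sum_{\gamma\in\Gamma_0}E(\gamma)=1\Big\},\qquad\mathcal C\setminus\{0\}\cong\mathcal C_1\times\mathbb R .$$

## 7. Proof of Theorem C

**Step 1: extension to sums of curves.** A *support* of $E\in\mathcal C$ is a compact set $K$ of pairwise disjoint laminations with $E(\gamma)=\max_{F\in K}i(F,\gamma)$ for all $\gamma\in\mathcal S$. If $E$ is given by (1), the duality in (B2) shows that one support is
$$K=\Big\{\sum_{j,k}c_{jk}\,i(\nu_k,\hat H)\,\mu_j\ :\ \hat H\in\widehat{\mathcal{ML}},\ \|\hat H\|\le1\Big\}.\tag{5}$$
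Here a weighted node $ws$ is regarded as the vector $(0,w)$ in the factor of $s$.

For a finite formal sum $\eta=\sum a_l\gamma_l$ of arbitrary curves with $a_l\ge0$, put
$$E(\eta)=\max_{F\in K}\sum_la_l\,i(F,\gamma_l).$$
This does not depend on $K$. Indeed, two supports $K,K'$ define the same function on $\mathcal{ML}$ by continuity. That function vanishes on $K$, so $K\cup K'$ is pairwise disjoint and lies in the cone of one ergodic system. Both maxima are continuous functions of the vector of intersection numbers with this system. By Proposition 4.1(c) they agree on a dense subset of the orthant, hence everywhere.

The value $E(\eta)$ is jointly continuous in $E$ and the coefficients $a_l$. Indeed, if $E_n\to E$, then supports $K_n$ of $E_n$ are uniformly bounded, and every Hausdorff limit of them is a support of $E$. By (5), formula (1) remains valid with $\eta$ in place of $\gamma$.

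**Step 2: a continuous choice of lamination.** Let $E\neq0$, and view $\mathcal{ML}$ inside $\mathbb R^{\Gamma_0}$. The function $a\mapsto E(\sum_{\gamma\in\Gamma_0}a_\gamma\gamma)$ is the support function of $K$ on the positive orthant. Its gradient exists almost everywhere and lies in $K\setminus\{0\}$. Define
$$V_0(E)=\int_{[0,1]^{\Gamma_0}}\nabla E(a)\,da .$$
The embedding in $\mathbb R^{\Gamma_0}$ is linear on the cone spanned by $\mu$. So $V_0(E)$ is a nonzero lamination in that cone. Each coordinate of $V_0(E)$ is a difference of integrals of $E$ over two opposite faces of the cube, so $V_0$ is continuous.

Put $\eta_0=\sum_{\gamma\in\Gamma_0}\gamma$ and $V=V_0(E)/i(V_0(E),\eta_0)$.

**Step 3: the homotopy.** For $0\le t\le1$ define
$$E_t(\gamma)=E\big((1-t)\gamma+t\,i(V,\gamma)\,\eta_0\big).$$
This is continuous in $(E,t)$ and homogeneous in $E$. We have $E_0=E$ and $E_1=E(\eta_0)\,i(V,\cdot)$. Also $E_t\ge(1-t)E$, so no $E_t$ is zero. If $E=i(F,\cdot)$, then $V=F/i(F,\eta_0)$ and $E_t=E$ for all $t$.

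It remains to check that $E_t\in\mathcal C$. Write $V=\sum v_l\mu_l$ and put $J_{lj}=v_l\,i(\eta_0,\mu_j)$. Then $E_t$ is given by (1) with $c$ replaced by $((1-t)I+tJ)c$. Since $i(V,\eta_0)=1$, we have $J^2=J$. Therefore
$$(1-t)I+tJ=e^{-u}\exp(uJ)\qquad\text{when }1-t=e^{-u}.$$
By Proposition 5.4 and the closedness of $\mathcal P$, the matrix $((1-t)I+tJ)c$ lies in $\mathcal P$ for all $t\in[0,1]$. Theorem A gives $E_t\in\mathcal C$. ∎

## 8. The upper bound in Theorem D

We use these standard facts about train tracks ([PH, Chapters 2–3]; for the Lipschitz property see [LuS]).

* $\mathcal{ML}$ is covered by the weight cones $V$ of finitely many complete train tracks.
* If a sum of laminations is carried by a track, so are the summands, and their weights add.
* The span $L$ of $V$ has dimension $2\xi$. It carries Thurston's nondegenerate alternating form $\omega$, and $|\omega(F,G)|\le C\,i(F,G)$ on $V$.
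* Dehn–Thurston coordinates and the functions $i(\gamma,\cdot)$ are piecewise linear on $V$.
* The intersection number is Lipschitz on bounded sets.

Fix two such cones $V\subset L$ and $V'\subset L'$. Let $\Delta\subset V$ and $\Delta'\subset V'$ be the slices of total weight one. For $N\in\mathbb N$, let $Z_N\subset L\otimes L'$ be the set of tensors $\sum_jp_j\,u_j\otimes v_j$ such that $\sum p_j=1$, each $p_j\ge1/N$, the $u_j\in\Delta$ are pairwise disjoint, and the $v_j\in\Delta'$ are pairwise disjoint.

**Lemma 8.1.** *$Z_N$ can be covered by $O(\varepsilon^{-(\xi^2+2\xi-1)})$ balls of radius $\varepsilon$.*

*Proof.* Constants may depend on $N$. Put $u=\sum p_ju_j$ and $v=\sum p_jv_j$. Then
$$\sum p_j\,u_j\otimes v_j=u\otimes v+\sum p_j\,(u_j-u)\otimes(v_j-v).\tag{6}$$
Cover each of $\Delta$ and $\Delta'$ by $O(\varepsilon^{-(2\xi-1)})$ balls of radius $\varepsilon$. Fix one ball for $u$ and one for $v$. It suffices to cover the corresponding tensors by $O(\varepsilon^{-(\xi-1)^2})$ balls. The term $u\otimes v$ is now known up to $O(\varepsilon)$.

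Let $K$ be the set of all $u_j$ that occur in these tensors. If $x,x'\in K$ come from sums $u,u'$, then
$$|\omega(x,x')|\le C\,i(x,x')\le CN^2\,i(u,u')=O(\varepsilon),$$
because $i(u,u)=0$ and $|u-u'|\le2\varepsilon$. Fix $x_0\in K$, and let $D$ be the closure of $\operatorname{conv}K-\operatorname{conv}K$. By bilinearity, $\omega=O(\varepsilon)$ on pairs from $D\cup\{x_0\}$.

The set $D$ is bounded, convex and symmetric, and lies in the hyperplane of total weight zero. By John's ellipsoid theorem, this hyperplane has an orthonormal basis $f_1,\dots,f_{2\xi-1}$ with bounded numbers $a_k\ge0$ such that $a_kf_k\in D$ and the $k$-th coordinate is $O(a_k)$ on $D$.

The basis $x_0,f_1,\dots,f_{2\xi-1}$ of $L$ is bounded, and its determinant is bounded away from zero. So the Pfaffian of $\omega$ in this basis is bounded away from zero. Hence there is a perfect matching of the basis vectors such that $|\omega|$ is bounded below on every matched pair.

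The vector matched with $x_0$ has $a_k=O(\varepsilon)$. Each of the other $\xi-1$ pairs has $a_ka_l=O(\varepsilon)$. For such a pair there is $\theta\in[0,\frac12]$ such that its two numbers are $O(\varepsilon^\theta)$ and $O(\varepsilon^{1-\theta})$.

Do the same in $L'$, obtaining $f'_l$ and $a'_l$. Since $u_j-u\in D$, the coefficient of $f_k\otimes f'_l$ in the last sum of (6) is $O(a_ka'_l)$. The exceptional row and column are $O(\varepsilon)$. The other coefficients form $(\xi-1)^2$ blocks of size $2\times2$, with bounds of order
$$\varepsilon^{\theta+\theta'},\quad\varepsilon^{1+\theta-\theta'},\quad\varepsilon^{1-\theta+\theta'},\quad\varepsilon^{2-\theta-\theta'} .$$
Each block is covered by $O(\varepsilon^{-(1-\theta-\theta')-|\theta-\theta'|})=O(\varepsilon^{-1})$ cubes of side $\varepsilon$. Multiplying over the blocks proves the lemma. ∎

Fix a finite set $\Gamma\supset\Gamma_0$ of curves. By Theorem 5.3, each nonzero $A\in\mathcal B$ is a positive multiple of a map $\gamma\mapsto\sum p_j\,i(\gamma,u_j)v_j$ whose tensor lies in $Z_N$, for some $V$, $V'$ and $N$.

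The function $i(\gamma,\cdot)$ is linear on the cone spanned by the $u_j$. It therefore agrees there with one of the finitely many linear forms that describe it on $V$. So $(A\gamma)_{\gamma\in\Gamma}$ is a multiple of the image of the tensor under one of finitely many linear maps. By Lemma 8.1, these tuples lie in a countable union of bounded sets of upper box dimension at most $\xi^2+2\xi$.

There are countably many multicurves $\sigma$. For each of them, $Y$ ranges over a manifold of dimension at most $2\xi$. The function $\operatorname{Ext}_Y(F)^{1/2}$ is locally Lipschitz in $(Y,F)$, by (B2) and the facts above. Theorem A thus shows that the restriction $\mathcal C|_\Gamma\subset\mathbb R^\Gamma$ has Hausdorff dimension at most $\xi^2+4\xi$.

This set is the cone over $\mathcal C_1|_\Gamma$, so $\mathcal C_1|_\Gamma$ has Hausdorff dimension at most $\xi^2+4\xi-1$. The same bound holds for its covering dimension [HW]. The compact space $\mathcal C_1$ is the inverse limit of the spaces $\mathcal C_1|_\Gamma$, so it satisfies the bound as well. ∎

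## 9. The lower bound in Theorem D

Let $\alpha$ be a pants decomposition and let $Y$ be the noded surface with nodes $\alpha$. Near $Y$, extremal length on the cone spanned by $\alpha$ is quadratic to leading order. We compute the next term and show that it has no continuous linear symmetry, even modulo quadratic forms. This lets us recover the matrix in (1).

**Lemma 9.1.** *There is a function*
$$\Phi=Q+\sum_{u\in\mathcal U}\kappa_u\,u^2\log|u|,$$
*where $Q$ is a quadratic form, $\mathcal U$ is a finite spanning set of pairwise non-proportional linear forms on $\mathbb R^\xi$, and every $\kappa_u\ne0$, such that*
$$\operatorname{Ext}_{Y[Tw]}\Big(\sum_kTw_ky_k\,\alpha_k\Big)=T\sum_kw_ky_k^2-\Phi(y)+o(1)\qquad(T\to\infty).$$
*The error is locally uniform in $w\in\mathbb R^\xi_{>0}$ and in $y\in U=\{y\in\mathbb R^\xi_{>0}:u(y)\ne0\text{ for all }u\in\mathcal U\}$.*

*Proof.* Let $\ell\in\mathbb R_{>0}^\xi$. Each component of $Y$ is a sphere with punctures $0,1,\infty$. Label a puncture by $\ell_k$ if it belongs to the node $\alpha_k$, and by $0$ if it is a puncture of $S$. Call the three labels $a,b,c$, with $a>0$. Since $\xi\ge2$, none of the forms $a\pm b\pm c$ vanishes identically in $\ell$. Assume that none vanishes at $\ell$.

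*Conformal radii.* The following computation is classical; compare [Kol]. Put
$$B=b^2-a^2-c^2,\qquad v^2=c^2z^2+Bz+a^2,\qquad\phi=\frac{v\,dz}{z(1-z)} .$$
The discriminant $\delta=B^2-4a^2c^2=\prod_{\pm,\pm}(a\pm b\pm c)$ is nonzero. The double cover defined by $v$ has genus zero, and $\phi$ has real residues on it. So $h=\operatorname{Re}\int\phi$ is single-valued there. We normalize it to be odd under the covering involution.

Then $h$ vanishes at the branch points, which include all zeros of $\phi$ and all punctures labelled $0$. The function $|h|$ descends to the sphere and has no critical points where it is positive. In the metric $|\phi|/2\pi$, the set $\{|h|>0\}$ is therefore a union of half-infinite cylinders. There is one for each positive label, and its circumference is that label.

On the cylinder at $0$, take the branch with $v(0)=a$. Then $h=a\log|\zeta|$ for a conformal coordinate $\zeta=z/r_a+O(z^2)$ onto the punctured unit disc, with $r_a>0$. Now
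$$\phi=\Big(\frac{a^2}z+\frac{b^2}{1-z}-c^2\Big)\frac{dz}v .$$
Writing $B'=a^2-b^2-c^2$ and integrating gives
$$h=-a\log\frac{|2a^2+Bz+2av|}{|z|\,|\delta|^{1/2}}+b\log\frac{|2b^2+B'(1-z)+2bv|}{|1-z|\,|\delta|^{1/2}}-c\log\frac{|2c^2z+B+2cv|}{|\delta|^{1/2}} .$$
Each term is odd in $v$, so the normalization is correct. Letting $z\to0$, we find
$$a\log r_a=a\log(4a^2)-\tfrac12\sum_{\pm,\pm}(a\pm b\pm c)\log|a\pm b\pm c| .$$
Multiply by $a$ and add the corresponding expressions at the other punctures with positive label. This gives
$$\sum a^2\log r_a=\sum a^2\log(4a^2)-\tfrac12\sum_{\pm,\pm}(a\pm b\pm c)^2\log|a\pm b\pm c|.\tag{7}$$

*The function $\Phi$.* From now on, measure the radii in the fixed plumbing coordinates. This multiplies each radius by a constant. Let $r,r'$ be the radii on the two sides of $\alpha_k$, and put
$$\rho_k(\ell)=\frac1{2\pi}\log(rr'),\qquad\Phi(\ell)=\sum_k\rho_k(\ell)\,\ell_k^2 .$$
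Up to a quadratic form, $2\pi\Phi$ is the sum of (7) over the components of $Y$.

The forms $a\pm b\pm c$ that involve at least two variables all have negative coefficients in this sum, so they do not cancel. They also span. Indeed, each $\alpha_k$ shares a pair of pants with some other $\alpha_j$, and that pair of pants contributes one of the families
$$\ell_k\pm\ell_j\pm\ell_i,\qquad\ell_k\pm\ell_j,\qquad2\ell_k\pm\ell_j,\qquad\ell_k\pm2\ell_j .$$
The span of each family contains $\ell_k$. So $\Phi$ has the stated form, and our assumption on $\ell$ says that $\ell\in U$.

*Gluing.* Put $M=Tw$, and glue the components by $\zeta\zeta'=e^{-2\pi(M_k+\rho_k)}$. The resulting surface $X'$ carries a quadratic differential made of cylinders with cores $\alpha_k$, circumferences $\ell_k$ and moduli $M_k+\rho_k$. Hence
$$\operatorname{Ext}_{X'}\Big(\sum_k(M_k+\rho_k)\ell_k\,\alpha_k\Big)=\sum_k(M_k+\rho_k)\ell_k^2.\tag{8}$$
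We have $r\zeta=z+O(z^2)$. Interpolating between these two coordinates on $e^{-\pi M_k}\le|z|\le2e^{-\pi M_k}$ gives a map $Y[M]\to X'$ that respects $\alpha$ and has dilatation $1+O(e^{-\pi\min M_k})$. So (8) holds on $Y[M]$ up to an error $o(1)$.

Given $y\in U$, the implicit function theorem solves the equations $(Tw_k+\rho_k(\ell))\ell_k=Tw_ky_k$ with $\ell=y+O(1/T)$. The right side of (8) becomes
$$\sum_kTw_ky_k\ell_k=\sum_ky_k\big(Tw_ky_k-\rho_k(\ell)\ell_k\big)=T\sum_kw_ky_k^2-\Phi(y)+o(1).$$
All the estimates are locally uniform. ∎

For a real $\xi\times\xi$ matrix $J$, put
$$D_J\Phi(y)=d\Phi_y(Jy)=\sum_u2\kappa_u\,u(y)\,u(Jy)\log|u(y)|+\text{a quadratic form}.$$
We claim that $D_J\Phi$ is a quadratic form on $U$ only if $J=0$. Suppose it is one. Restrict to a generic line meeting $U$, and continue analytically around the zero of a single form $u$. The monodromy of the logarithm forces $u(y)u(Jy)$ to vanish on the line. Hence $u\circ J=0$ for all $u\in\mathcal U$, and $J=0$ because $\mathcal U$ spans.

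Point evaluations span the dual of any finite-dimensional space of functions. So there are linear maps $\Lambda$ and $\Lambda'$, each built from evaluations at finitely many points of $U$, with the following properties.

* $\Lambda$ takes values in $\mathbb R^{\xi^2}$ and kills quadratic forms, and $J\mapsto\Lambda(D_J\Phi)$ is an isomorphism.
* $\Lambda'$ takes values in $\mathbb R^\xi$ and sends a quadratic form to its diagonal coefficients.

For a matrix $R\in\mathcal P$ and $w\in\mathbb R^\xi_{>0}$, define
$$f^T_{R,w}(x)=\operatorname{Ext}_{Y[Tw]}\Big(\sum_kTw_k(Rx)_k\,\alpha_k\Big),\qquad E^T_{R,w}(\gamma)=f^T_{R,w}\big((i(\gamma,\alpha_j))_j\big)^{1/2}.$$
By Theorem A and Proposition 5.4, $E^T_{R,w}\in\mathcal C$. It depends continuously on $(R,w)$. It also determines $f^T_{R,w}$ on $\mathbb R^\xi_{\ge0}$, because weighted curves are dense in $\mathcal{ML}$ and every nonnegative vector is the intersection vector of a lamination with $\alpha$.

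Let $\mathbf 1=(1,\dots,1)$. By Lemma 9.1, uniformly for $(R,w)$ near $(I,\mathbf 1)$,
$$\big(-\Lambda f^T_{R,w},\ T^{-1}\Lambda'f^T_{R,w}\big)\longrightarrow H(R,w):=\Big(\Lambda(\Phi\circ R),\ \big(\textstyle\sum_kw_kR_{kj}^2\big)_j\Big).\tag{9}$$
The map $H$ is smooth on a full neighbourhood of $(I,\mathbf 1)$. Its derivative at that point is block triangular and invertible. By Proposition 5.4, we can therefore choose a closed cube $\Omega\subset\mathcal P\times\mathbb R^\xi_{>0}$ of dimension $\xi^2+\xi$, close to $(I,\mathbf 1)$, on which $H$ is injective.

The left side of (9) is determined by $E^T_{R,w}$. Hence, for large $T$, every fibre of the map
$$\Omega\to\mathcal C\setminus\{0\},\qquad(R,w)\mapsto E^T_{R,w},$$
has diameter less than half the side of $\Omega$.

Suppose the image had dimension less than $\xi^2+\xi$. Pulling back a sufficiently fine cover would give a cover of $\Omega$ of multiplicity at most $\xi^2+\xi$, with no member meeting two opposite faces. This contradicts Lebesgue's covering theorem [HW]. Therefore
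$$\xi^2+\xi\le\dim(\mathcal C_1\times\mathbb R)\le\dim\partial\mathcal T+1 .$$
This completes the proof of Theorem D. ∎
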